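\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Samp}{\mathrm{Samp}}

\title[A generator for regular branching programs]
{A generator with logarithmic seed for regular branching programs of small width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an explicit pseudorandom generator with error $\eps$ and seed
length $O(\log n+\log n\log(1/\eps)/\log\log n)$ for regular read-once
branching programs of length $n$ and width at most $(\log n)^{1-\gamma}$
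(Theorem \ref{main}). For inverse polylogarithmic error this is the optimal
order $\log n$, which was open even for constant width and constant error.
The passage between scales is governed by a swapping function resembling that
of Muscalu, Tao and Thiele. The same generator is unpredictable for all
programs of this width, regular or not (Proposition \ref{predict}).
\end{abstract}

\maketitle

\section{Introduction}

A computation with little memory that reads each random bit once is described
by a product of matrices, with one factor for each bit. A pseudorandom
generator replaces the independent bits by a small family of strings over which
this product has nearly the same average. The classical generators of Nisan
\cite{nisan} and of Impagliazzo, Nisan and Wigderson \cite{inw} double the
length of their output repeatedly, and they spend about $\log n$ random bits on
each of the $\log n$ doublings. Braverman, Rao, Raz and Yehudayoff \cite{brry}
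found that about $\log\log n$ bits per doubling suffice when the program is
regular and narrow; see also Brody and Verbin \cite{bv}. For the smaller class
of permutation programs of constant width, Kouck\'y, Nimbhorkar and Pudl\'ak
\cite{knp} reduced this cost to a constant. Their dependence on the width was
improved by De \cite{de}, Steinke \cite{steinke}, and most recently Cohen,
Doron and Goldgraber \cite{cdg}. For regular programs the factor $\log\log n$
has remained since 2010. In this article we remove it.

We recall the definitions. A \emph{branching program} of length $n$ and width
$w$ computes a function
$$f(x)=\big(B_0(x_0)B_1(x_1)\cdots B_{n-1}(x_{n-1})\,u\big)(v),
\qquad x\in\{0,1\}^n .$$
Here each $B_i(0)$ and $B_i(1)$ is a $w\times w$ matrix of zeros and ones with
a single one in every row, $v$ is the initial state, and $u\in\{0,1\}^w$ marks
the accepting states. The program is \emph{regular} if all the matrices
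$$T_i=\tfrac12\big(B_i(0)+B_i(1)\big)$$
are doubly stochastic. It is a \emph{permutation program} if all $B_i(0)$ and
$B_i(1)$ are permutation matrices. A map $G:\{0,1\}^s\to\{0,1\}^n$ has
\emph{seed length} $s$, and it has \emph{error} $\eps$ on $f$ if
$|\E f\circ G-\E f|\le\eps$. Averages are uniform unless stated otherwise. As
in \cite{cl}, a generator is called \emph{explicit} if it is computable in
space $O(s)$. Logarithms are to base $2$.

The following bounds are known.

\begin{theorem}\label{known}
There are explicit generators with error $\eps\le 1/2$ and the following seed
lengths. For all programs \cite{nisan,inw}:
$$O\big(\log n\,\log(nw/\eps)\big).$$
For regular programs \cite{brry}:
\begin{equation}\label{brrybound}
O\big(\log n\,(\log\log n+\log(w/\eps))\big).
\end{equation}
For permutation programs \cite{cdg}:
\begin{equation}\label{cdgbound}
O\big(\log n\,\log(w/\eps)\big).
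\end{equation}
\end{theorem}

The generator of \cite{inw} achieves all three bounds, and there are limits to
what it can do. In particular, (\ref{cdgbound}) cannot be improved by an
analysis that uses only the spectral gap of its expanders \cite{hpv}. More is
known for objects weaker than generators. Hitting sets for regular programs
with seed length $O(w\log n)$ are in \cite{brry}. Weighted generators, which
average against a signed measure, reach
$O(\log n\,(\sqrt{\log(1/\eps)}+\log w+\log\log n)+\log(1/\eps))$ for regular
programs \cite{cw}. This is better than our bound for small $\eps$, but it
again contains the term $\log n\log\log n$.

A random map has seed length $O(\log(nw/\eps))$. An explicit generator of this
quality for all programs would prove $\mathbf{BPL}=\mathbf{L}$. The test case
left by the work just described is the following.

\begin{conjecture}\label{conj}
For every fixed $w$ and $\eps$ there is an explicit generator with seed length
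$O(\log n)$ and error $\eps$ on regular programs of length $n$ and width $w$.
\end{conjecture}

Our main theorem proves this conjecture and allows $w$ and $1/\eps$ to grow.

\begin{theorem}\label{main}
Fix $0<\gamma<1$. Let $w\le(\log n)^{1-\gamma}$ and $1/n\le\eps\le1/2$. There
is an explicit generator $G$ with seed length
\begin{equation}\label{seed}
s\le C\log n\,\Big(1+\frac{\log(1/\eps)}{\log\log n}\Big)
\end{equation}
such that every regular program $f$ of length $n$ and width $w$ satisfies
\begin{equation}\label{error}
|\E f\circ G-\E f|\le\eps .
\end{equation}
The constant $C$ depends only on $\gamma$.
\end{theorem}

For $\eps=(\log n)^{-\kappa}$ with $\kappa$ fixed, the seed length is
$O(\log n)$, and $G$ is computable in logarithmic space and polynomial time.
Throughout the stated range we gain a factor of order $\log\log n$ over
(\ref{brrybound}). We also improve (\ref{cdgbound}) for permutation programs
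whenever $w/\eps$ tends to infinity. For very small $\eps$ we claim only the
running time $2^{O(s)}$ that follows from the space bound. Using Theorem
\ref{main} with $\gamma=1/2$ if $w/\eps\le\sqrt{\log n}$, and
(\ref{brrybound}) otherwise, we obtain:

\begin{corollary}
The bound (\ref{cdgbound}) holds for regular programs, for all $n$, $w$ and
$\eps\le1/2$.
\end{corollary}

The commutative case of width two shows that the order $\log n$ is optimal.
Every parity is computed by a permutation program of width two. If $2^s<n$,
some nonzero linear form on $\F_2^n$ vanishes on the image of $G$, and the
error on this parity is $1/2$.

Our accounting of seed lengths has a parallel in the work of Muscalu, Tao and Thiele \cite{mtt} on a
Cantor group model of the scattering transform; see also Kova\v{c}
\cite{kovac}. They estimate a long noncommutative product by iterating a
\emph{swapping inequality} between neighbouring scales. Since the number of
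scales is unbounded, the inequality must hold with its exact scaling constant.
The natural size function fails this test, so they subtract a term of lower
order, $|z|^2-|z|^3$ in place of $|z|^2$, whose gain pays for the nonlinear
errors. We use their terminology and a correction of similar form. Our scale parameter $\mu$ doubles
at each step, the natural cost is proportional to $\mu$, and the corrected cost
is $\mu-\frac12\sqrt\mu$. The role of this swapping function is to make
(\ref{seed}) linear in $\log(1/\eps)$. Without it, Lemmas \ref{bottom},
\ref{compose} and \ref{weighted} below give the square of the bracket in
(\ref{seed}). That is enough for Conjecture \ref{conj}, but is worse than
(\ref{brrybound}) for small $\eps$.

Several ingredients are borrowed. The recursion with many children in
Lemma \ref{compose} follows Nisan and Zuckerman \cite{nz} and Armoni
\cite{armoni}. Lemma \ref{alphabet} is a version of the gradually increasing
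independence of \cite{gmrtv,gy}, analysed by an expansion of the kind used for
bounded independence plus noise \cite{hlv,fk}. The use of one sampler seed for
many blocks is from \cite{armoni,hz}. The expansion in products of errors is
akin to the error reduction for weighted generators in \cite{bcg,cl}, although
our signs occur only in the analysis. The weight argument of Section
\ref{regular-section} is that of \cite{brry}. Finding a small object by
exhaustive search is a standard device, and here it is the reason for the
restriction on $w$.

In Section \ref{short-section} we construct a generator for short programs,
assuming the swapping property. That property is proved in Section
\ref{swap-section}. Section \ref{regular-section} passes to long regular
programs and proves Theorem \ref{main}. Section \ref{predict-section} treats
prediction. The appendix contains the weight bound of \cite{brry} in the form
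we need.

\section{A generator for short programs}\label{short-section}

All constants may depend on $\gamma$ and on nothing else. We assume that $n$ is
large in terms of $\gamma$, since for bounded $n$ the identity map is a
generator. Put
$$b=\Big\lfloor\frac\gamma4\log\log n\Big\rfloor,\qquad
K=\Big\lceil\frac{\log(1/\eps)}b\Big\rceil,\qquad
c=\Big\lceil\frac{64}\gamma\Big\rceil+4,$$
$$L=100cKb,\qquad k=10K,\qquad \Lambda=(\log n)^2 .$$
Let $\mu_*$ be the largest power of two with $\mu_*^4\le K$, and let
$d=2^{b\mu_*}$. Our aim (\ref{seed}) is a seed of length $O(K\log n)$. Note
that $Kb\le2\log n$ and $\log d\le\min(Kb,\log n)$. Each of $k$, $w^2$ and $L$
is at most $\Lambda$, and so is any quantity of size $O(K\log n)$. We shall
absorb such quantities by means of
\begin{equation}\label{absorb}
8\Lambda^42^m\le2^{cm}\qquad(m\ge b).
\end{equation}

Write $\Sigma_a=\F_2^a$. In this section and the next, a \emph{program} over
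$\Sigma_a$ is a sequence of maps $M_i$, called layers, from $\Sigma_a$ to the
stochastic $w\times w$ matrices. No regularity is assumed. We put
$$M(x)=\prod_iM_i(x_i),\qquad \overline M_i=\E M_i,\qquad
\overline M=\prod_i\overline M_i ,$$
with all products in ascending order. The norm $\|\cdot\|$ is the operator norm
on $\ell^\infty$, so stochastic matrices have norm one. The error of a map $Y$
on $M$ is $\|\E M(Y)-\overline M\|$. Short programs may be padded with identity
layers.

Let $b\le m\le\log d$. A program of length $d$ is \emph{$m$-local} if its
nonconstant layers lie in the union of at most $k$ dyadic intervals of length
$2^m$. An \emph{$(m,a,\ell)$-generator} is a map into $\Sigma_a^d$ with error
at most $2^{-\ell}$ on every $m$-local program over $\Sigma_a$.

We use two published constructions.

\smallskip\noindent
\emph{Small bias} \cite{nn,aghp}. For all $\nu$ and $r$ there is a map
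$e:\{0,1\}^{2r}\to\F_2^\nu$ whose bias
$\max_{\zeta\ne0}|\E_y(-1)^{\zeta\cdot e(y)}|$ is at most $\nu2^{-r}$. Each of
its bits is computable in space $O(r+\log\nu)$.

\smallskip\noindent
\emph{Samplers} (\cite{rvw}, in the form stated in \cite[Section 4.1]{cl}). For
all $\nu$ and $0<\alpha,\rho<1/2$ there is a map $\Samp(X,y)\in\{0,1\}^\nu$,
where $X$ has $\nu+O(\log(1/\alpha\rho))$ bits and $y$ has
$O(\log(1/\alpha)+\log\log(1/\rho))$ bits, with the following property. For
every $F:\{0,1\}^\nu\to[0,1]$, all but a fraction $\rho$ of the strings $X$
satisfy
$$|\E_yF(\Samp(X,y))-\E F|\le\alpha .$$
The map is computable in space $O(\nu+\log(1/\alpha\rho))$. We call $\alpha$
its accuracy and $\rho$ its failure probability.

\smallskip
Plancherel's identity for Walsh characters has two consequences for a map $e$
of bias $\lambda$. First, any $j$ bits of $e(y)$ have a distribution within
$2^{j/2}\lambda$ of the uniform one in $\ell^1$. Second, if $M_i$ is a layer
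over $\F_2^\nu$ and $M_i^e(\xi)=\E_yM_i(\xi+e(y))$, then every entry of
$M_i^e-\overline M_i$ has mean zero and $L^2$ norm at most $\lambda$. Hence
\begin{equation}\label{smooth}
\E_\xi M_i^e(\xi)=\overline M_i,\qquad
\E_\xi\|M_i^e(\xi)-\overline M_i\|\le w^2\lambda .
\end{equation}

\begin{lemma}\label{expand}
Let $N_j$ and $S_j$ be finitely many stochastic matrices, and let
$D_j=N_j-S_j$. For a set $I$ of indices, let $\Pi_I$ be the product whose
$j$-th factor is $D_j$ for $j\in I$ and $S_j$ otherwise. Then for $q\ge1$,
$$\Big\|\prod_jN_j-\sum_{|I|<q}\Pi_I\Big\|\le
\sum_{|I|=q}\ \prod_{j\in I}\|D_j\| .$$
\end{lemma}

\begin{proof}
We have $\prod N_j=\sum_I\Pi_I$. Group the sets with at least $q$ elements
according to their $q$ smallest elements. Within one group, the factors after
the $q$-th of these elements sum to a product of matrices $N_j$, which has
norm one.
\end{proof}

The smallest scale is handled by a search. The range of the search is kept
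small by using a small alphabet. Larger alphabets are then treated one piece at
a time.

\begin{lemma}\label{bottom}
Let $a\le\Lambda$ and $b\le\ell\le3L$. There is a $(b,a,\ell)$-generator with
seed length $O(\lceil a/b\rceil\,\ell)$, each symbol of which is computable in
space $O(K\log n)$.
\end{lemma}

\begin{proof}
Put $j=\lceil a/b\rceil$ and $\delta=2^{-\lceil\ell\rceil}/(jw)$, so that
$\log(1/\delta)=O(\ell)$. We first construct a generator over $\Sigma_b$ with
error $w\delta$.

Every $b$-local program is a convex combination of $b$-local programs whose
matrices consist of zeros and ones. Indeed, decompose each layer separately,
using constant layers for the constant ones. It therefore suffices to achieve
error $\delta$ on each matrix entry of each such program. Call these entries
tests. A test is specified by
\begin{itemize}
\item the positions of $k$ intervals,
\item at most $k2^b$ tables $\Sigma_b\times\{1,\dots,w\}\to\{1,\dots,w\}$,
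\item one map of the states for each of the at most $k+1$ gaps between and
around the intervals,
\item a row and a column.
\end{itemize}
Since $4^b\le(\log n)^{\gamma/2}$, this takes at most
$$Q=O\big(k(\log d+4^bw\log(2w))\big)=O(K\log n)$$
bits. A test depends on at most $\tau=k2^bb=O(K\log n)$ input bits.

Choose $e$ with values in $\Sigma_b^d$ and bias at most $2^{-\tau}\delta/2$.
Its seed has length $O(K\log n)$, and its error on each test is at most
$\delta/2$. Choose a sampler into the seed space of $e$ with accuracy
$\delta/2$ and failure probability $2^{-Q-2}$. Then $X$ has $O(K\log n)$ bits
and $y$ has $O(\ell+\log Q)=O(\ell)$ bits. By the union bound there is an $X$
for which
$$y\mapsto e(\Samp(X,y))$$
has error at most $\delta$ on all tests. We take the first such $X$. To find
it, enumerate all $X$ and all tests. For each pair, compute the two averages
exactly by enumerating $y$ and the relevant input bits. This takes space
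$O(K\log n)$.

Now cut a symbol of $\Sigma_a$ into $j$ pieces of at most $b$ bits, and use an
independent copy of this generator for each piece. If all pieces but one are
fixed in every position, a $b$-local program is a $b$-local program in the
remaining piece. We may thus replace the copies by uniform strings one at a
time, with total error at most $jw\delta\le2^{-\ell}$.
\end{proof}

The preceding argument multiplies the seed length by the number of pieces. At
larger scales we need to enlarge the alphabet at an additive cost.

\begin{lemma}\label{alphabet}
Let $a$ be even, $4cm\le a\le a'\le\Lambda$ and $\ell\ge1$. From an
$(m,a,\ell)$-generator with seed length $s$ we obtain an
$(m,a',\ell-1)$-generator with seed length
$$s+O\big(\ell a'/a+a'+\log d\big).$$
\end{lemma}

\begin{proof}
Let $Y$ be the given generator. Put $t=k2^m$ and $q=\lceil4(\ell+1)/a\rceil$.
Choose $e:\Sigma_a\to\Sigma_{a'}$ with bias at most $\lambda=a'2^{-a/2}$. Let
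$X\in\Sigma_{a'}^d$ be independent of $Y$, with bias at most
$\lambda'=2^{-qa'-\ell-1}$. The seed of $X$ has the length allowed in the
statement. The new generator is
$$x_i=X_i+e(Y_i).$$

Let $M$ be $m$-local. For fixed $X$, the product $M(x)$ is an $m$-local program
in $Y$. Up to an error $2^{-\ell}$, its average is therefore
$\prod_iM_i^e(X_i)$. Apply Lemma \ref{expand} with $N_i=M_i^e(X_i)$ and
$S_i=\overline M_i$. At most $t$ of the $D_i$ are nonzero, and
$\Pi_\emptyset=\overline M$.

Suppose first that $X$ is uniform. By (\ref{smooth}), $\E\Pi_I=0$ for
$I\ne\emptyset$. By (\ref{smooth}) and (\ref{absorb}), the right side in Lemma
\ref{expand} has mean at most
$$(tw^2\lambda)^q\le2^{(cm-a/2)q}\le2^{-aq/4}\le2^{-\ell-1}.$$
There are at most $(2t)^q$ relevant sets with $1\le|I|\le q$. The term
belonging to such a set is bounded by $2^q$ and depends on at most $qa'$ bits
of $X$. Passing from uniform $X$ to the actual $X$ therefore costs at most
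$$(4t)^q2^{qa'/2}\lambda'\le2^{qa'}\lambda'=2^{-\ell-1}.$$
The three errors add up to $2^{-\ell+1}$.
\end{proof}

Next we describe how a generator of length $p\ge2$ produces one of length
$p^h$. Let $Y$ have seed length $r$ and values in $\Sigma_a^p$, with $a$ even.
Suppose that its error is at most $\eta$ on all programs of length $p$. Given
$a_0$ and $h$, put $s_j=a_0+jr$. Choose $e_j:\Sigma_a\to\Sigma_{s_j}$ with bias
at most $s_j2^{-a/2}$. Let $G_0$ be the identity on $\Sigma_{a_0}$, and define
\begin{equation}\label{recursion}
G_{j+1}(X,z)=\Big(G_j\big(X+e_j(Y_i(z))\big)\Big)_{0\le i<p},
\end{equation}
where $X\in\Sigma_{s_j}$ and $z\in\{0,1\}^r$. Then $G_j$ has seed length $s_j$
and produces $p^j$ symbols of $\Sigma_{a_0}$. Put
\begin{equation}\label{etaprime}
\eta'=\eta+pw^2s_h2^{-a/2}.
\end{equation}

\begin{lemma}\label{compose}
For $j<h$, the map $(X,z)\mapsto(X+e_j(Y_i(z)))_{0\le i<p}$ has error at most
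$\eta'$ on all programs of length $p$ over $\Sigma_{s_j}$. The map $G_h$ has
error at most $p^h\eta'$ on all programs of length $p^h$ over $\Sigma_{a_0}$.
\end{lemma}

\begin{proof}
Fix $X$ and average over $z$. The result is within $\eta$ of
$\prod_iM_i^{e_j}(X)$. By Lemma \ref{expand} with $q=1$ and (\ref{smooth}), the
mean distance of this product from $\overline M$ is at most
$pw^2s_h2^{-a/2}$. This proves the first assertion.

Let $\eps_j$ be the largest error of $G_j$. The first assertion allows us to
replace the $p$ seeds in (\ref{recursion}) by independent ones at a cost
$\eta'$. Hence $\eps_{j+1}\le\eta'+p\eps_j$. Since $\eps_0=0$, the second
assertion follows.
\end{proof}

We now let $\mu$ run through the powers of two from $1$ to $\mu_*$. In the next
section we shall choose a function $\beta$ and numbers $\ell_\mu$ such that
\begin{equation}\label{comparable}
\mu/2\le\beta(\mu)\le\mu,\qquad L\le\ell_\mu\le2L,\qquad\ell_{\mu_*}=L .
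\end{equation}
Given a constant $A$, call $\mu$ \emph{good} if we have constructed a
$(b\mu,4cb\mu,\ell_\mu)$-generator with seed length at most
$A\beta(\mu)\ell_\mu$. The \emph{swapping property} states that, for every
sufficiently large constant $A$,
\begin{equation}\label{swap}
\mu<\mu_*\ \text{ and }\ \mu\text{ is good}\quad\Longrightarrow\quad
2\mu\text{ is good}.
\end{equation}
It is essential that the same $A$ appears on both sides. Taking (\ref{swap})
for granted, we obtain the result of this section.

\begin{proposition}\label{short}
There are an even number $a\ge128cKb$ and a map $Y$ into $\Sigma_a^d$, with
seed length $O(K\log d)$, whose error is at most $8\cdot2^{-L}$ on all programs
of length $d$ over $\Sigma_a$.
\end{proposition}

\begin{proof}
By Lemma \ref{bottom}, $\mu=1$ is good if $A$ is large. By (\ref{swap}),
$\mu_*$ is good. This gives a $(\log d,4cb\mu_*,L)$-generator with seed length
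$O(\mu_*L)$. Every program of length $d$ is $(\log d)$-local.

Apply Lemma \ref{alphabet} three times, multiplying the symbol length by
$8\mu_*$ each time. The final symbol length is $a=2048cb\mu_*^4$, which lies
between $128cKb$ and $2048cKb$. Each application adds $O(\mu_*L)$ to the seed
length and doubles the error. Finally, $\mu_*L=O(K\log d)$.
\end{proof}

\section{The swapping function}\label{swap-section}

Define
$$\beta(\mu)=\mu-\tfrac12\sqrt\mu,\qquad \theta_\mu=\frac1{10\sqrt\mu},$$
and define $\ell_\mu$ downwards by $\ell_{\mu_*}=L$ and
$\ell_\mu=(1+\theta_\mu)\ell_{2\mu}$. The sum of $\theta_\mu$ over all powers
of two is less than $0.35$, so (\ref{comparable}) holds.

The correction term in $\beta$ produces a gain under doubling, namely
$\beta(2\mu)-2\beta(\mu)=(1-2^{-1/2})\sqrt\mu\ge\sqrt\mu/4$. Since
$2\theta_\mu\beta(\mu)\le\sqrt\mu/5$, we have
\begin{equation}\label{bellman}
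2(1+\theta_\mu)\beta(\mu)+\tfrac1{20}\sqrt\mu\le\beta(2\mu).
\end{equation}
The next lemma shows that this gain is enough.

\begin{lemma}\label{swaplemma}
Let $\mu<\mu_*$ be a power of two, $m=b\mu$, $\theta=\theta_\mu$ and
$L\le\ell\le2L$. From an $(m,4cm,(1+\theta)\ell)$-generator with seed length
$s$ we obtain a $(2m,8cm,\ell)$-generator with seed length at most
\begin{equation}\label{swapseed}
2s+C_1\sqrt\mu\,\ell ,
\end{equation}
where $C_1$ depends only on $\gamma$.
\end{lemma}

To deduce (\ref{swap}), take $\ell=\ell_{2\mu}$ and $A\ge20C_1$. If
$s\le A\beta(\mu)(1+\theta_\mu)\ell$, then (\ref{bellman}) bounds
(\ref{swapseed}) by $A\beta(2\mu)\ell$.

\begin{proof}
Think of an interval of length $2^{2m}$ as a square with rows of length $2^m$.
One copy of the given generator will run across the rows and supply each row
with a short seed. This leaves a small error in every row. A second copy will
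run along the rows and cancel the products of few such errors. Products of many
errors will be negligible.

\smallskip\noindent\emph{Parameters.} Put
$$t=k2^m,\qquad\sigma=\lceil40cm\sqrt\mu\,\rceil,\qquad
q=\Big\lceil\frac{\ell+2}\sigma\Big\rceil,$$
$$\lambda=2^{-2\sigma},\qquad\rho=2^{-2\ell-2},\qquad
\delta=2\cdot2^{-(1+\theta)\ell}.$$
Since $\mu^4\le K$, we have $\sigma\le41cKb\le\ell-2$. Hence
$q\le2\ell/\sigma$, and so
\begin{equation}\label{params}
q\le k,\qquad cmq\le\theta\ell/2,\qquad 3\le\theta\ell/2 .
\end{equation}

\smallskip\noindent\emph{A generator for one row.} Take a
$(b,10\sigma,5\sigma)$-generator from Lemma \ref{bottom} and keep its first
$2^b$ symbols. Its seed length is $O(\sigma^2/b)$. Apply Lemma \ref{compose} to
it with $p=2^b$, $h=\mu$ and $a_0=8cm$. We obtain a map $H$ into
$\Sigma_{8cm}^{2^m}$ with seed length
$$s_H=8cm+O(\mu\sigma^2/b)=O(b\mu^4)=O(\ell).$$
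By (\ref{absorb}), its error on all programs of length $2^m$ is at most
$$2^m(1+2^bw^2s_H)2^{-5\sigma}\le2^{m+cm-5\sigma}\le\lambda .$$

Choose a sampler into the seed space of $H$ with accuracy $\lambda/w$ and
failure probability $\rho$. Its first argument $X$ has $O(\ell)$ bits, and its
second argument has $a_1=O(\sigma)$ bits. By adding unused bits we may assume
$a_1\ge4cm$.

\smallskip\noindent\emph{The construction.} Apply Lemma \ref{alphabet} to two
independent copies of the given generator. We obtain $Y\in\Sigma_{a_1}^d$ and
$\xi\in\Sigma_{8cm}^d$, each with error at most $\delta$ on $m$-local programs.
Since $a_1/m=O(\sqrt\mu)$, their seeds have length $s+O(\sqrt\mu\,\ell)$.

Let $J_j=[j2^m,(j+1)2^m)$, for $0\le j<d/2^m$, be the rows. With $X$ uniform
and independent of $Y$ and $\xi$, the new generator is given by
\begin{equation}\label{rows}
x|_{J_j}=H\big(\Samp(X,Y_j)\big)+\xi|_{J_j}.
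\end{equation}
Its seed length satisfies (\ref{swapseed}).

\smallskip\noindent\emph{Averaging across the rows.} Let $M$ be $2m$-local.
Write $M_J$ for the product of its layers in a row $J$, and let $S_j$ be the
mean of $M_{J_j}$. Call a row active if it contains a nonconstant layer. The
indices of the active rows lie in at most $k$ dyadic intervals of length $2^m$.
In particular, there are at most $t$ active rows.

It follows that, for fixed $X$ and $\xi$, the product $M(x)$ is an $m$-local
program in $Y$. Its average over $Y$ is thus within $\delta$ of $\prod_jN_j$,
where
$$N_j=\E_y\,M_{J_j}\big(H(\Samp(X,y))+\xi|_{J_j}\big).$$
We expand $\prod_jN_j$ by Lemma \ref{expand}. Here $D_j=N_j-S_j$ vanishes for
inactive rows, and $\Pi_\emptyset=\overline M$.

\smallskip\noindent\emph{Products of many errors.} Fix $\xi$. A translate of a
program is a program with the same mean. Hence the average of
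$M_{J_j}(H(\cdot)+\xi|_{J_j})$ is within $\lambda$ of $S_j$. Apply the sampler
property to each matrix entry in each active row. Outside a set of $X$ of
probability at most $tw^2\rho$, we obtain $\|D_j\|\le2\lambda$ for all $j$. On
the exceptional set we still have $\|D_j\|\le2$. The right side in Lemma
\ref{expand} therefore has mean at most
$$(2t\lambda)^q+(2t)^q\,tw^2\rho .$$

\smallskip\noindent\emph{Products of few errors.} Now fix $X$ and a set $I$ of
indices of active rows with $1\le|I|<q$. Then
$$\Pi_I=\sum_{I'\subset I}(-1)^{|I\setminus I'|}P_{I'},$$
where $P_{I'}$ is the product with factors $N_j$ for $j\in I'$ and $S_j$
otherwise.

As a function of $\xi$, the matrix $P_{I'}$ is an average of programs, taken
over independent choices of $y$ for the rows in $I'$. In each of these
programs, the $i$-th layer is a translate of $M_i$ if $i$ lies in one of those
rows, and it is the constant $\overline M_i$ otherwise. These programs are
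$m$-local because $|I'|\le q\le k$. They all have mean $\overline M$ under the
uniform distribution. Therefore $\|\E_\xi P_{I'}-\overline M\|\le\delta$.

The signs sum to zero, and so $\|\E_\xi\Pi_I\|\le2^{|I|}\delta$. Summing over
$I$ gives at most $(3t)^q\delta$.

\smallskip\noindent\emph{Conclusion.} The error of (\ref{rows}) on $M$ is at
most
$$\delta+(3t)^q\delta+(2t\lambda)^q+(2t)^q\,tw^2\rho .$$
By (\ref{absorb}) and (\ref{params}),
\begin{align*}
\delta\le(3t)^q\delta&\le2^{cmq+1-\ell-\theta\ell}\le2^{-\ell-2},\\
(2t\lambda)^q&\le2^{(cm-2\sigma)q}\le2^{-\sigma q}\le2^{-\ell-2},\\
(2t)^q\,tw^2\rho&\le2^{2cmq}\rho\le2^{\ell}\rho=2^{-\ell-2}.
\end{align*}
The total is at most $2^{-\ell}$.
\end{proof}

We end the section by noting why a correction is needed. The function
$\beta(\mu)=\mu$ has no gain under doubling, so it can pay neither for the
factor $1+\theta$ nor for the second term of (\ref{swapseed}). If we accepted
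the loss of a fixed factor at every step instead, iteration would multiply
(\ref{seed}) by a positive power of $K$. For small $\eps$ this would cancel the
improvement over (\ref{brrybound}).

\section{Proof of inequality (\ref{error})}\label{regular-section}

Let $Y$ be the map of Proposition \ref{short}. Apply the recursion
(\ref{recursion}) with
$$p=d,\qquad a_0=1,\qquad h=\lceil\log n/\log d\rceil ,$$
and let $G$ consist of the first $n$ bits of $G_h$. The seed length is
$$s_h=1+h\cdot O(K\log d)=O(K\log n),$$
which is (\ref{seed}). By (\ref{etaprime}), (\ref{absorb}) and $\log d\le Kb$,
\begin{equation}\label{final}
hw^2\eta'\le2^{cKb}\big(2^{-100cKb}+2^{-64cKb}\big)\le2^{-Kb}\le\eps .
\end{equation}
Lemma \ref{compose} charges $\eta'$ to every interval of the recursion, which
is far too much. Following \cite{brry}, we charge each interval in proportion
to its weight.

\subsection*{The weight of an interval}

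We return to branching programs as in the introduction, padded to length $d^h$
with identity layers. For an interval $J$ of positions, let $B_J(x)$ and $T_J$
be the products of the $B_i(x_i)$ and of the $T_i$ over $i\in J$. Put
$\Delta_i=\frac12(B_i(0)-B_i(1))$. For $u\in\R^w$ define
$$W_J(u)=\sum_{i\in J}\big\|\Delta_i\,T_{J\cap(i,\infty)}\,u\big\|_\infty .$$
If $J$ is the union of consecutive intervals $J_0,\dots,J_{d-1}$, then
\begin{equation}\label{additive}
W_J(u)=\sum_{i=0}^{d-1}W_{J_i}\big(T_{J_{i+1}}\cdots T_{J_{d-1}}u\big).
\end{equation}
Replacing the factors $B_i(x_i)=T_i\pm\Delta_i$ by $T_i$ one at a time, from
right to left, we find for every $x$
\begin{equation}\label{pointwise}
\|B_J(x)u-T_Ju\|_\infty\le W_J(u).
\end{equation}
Regularity enters only through the following lemma from \cite{brry}, which is
proved in the appendix.

\begin{lemma}\label{weight}
For a regular program, every interval $J$ and every $u\in[0,1]^w$, we have
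$W_J(u)\le w^2$.
\end{lemma}

\subsection*{Summing over the scales}

For an interval $J$ of length $d^j$, let $\widetilde T_J=\E B_J(G_j)$.

\begin{lemma}\label{weighted}
For every branching program, every interval $J$ of length $d^j$ with $j\le h$,
and every $u\in\R^w$,
$$\|(\widetilde T_J-T_J)u\|_\infty\le j\eta'\,W_J(u).$$
\end{lemma}

\begin{proof}
For $j=0$ the left side vanishes. Let $j\ge1$, and split $J$ into consecutive
intervals $J_0,\dots,J_{d-1}$ of length $d^{j-1}$. Put
$P=\widetilde T_{J_0}\cdots\widetilde T_{J_{d-1}}$. Apply the first assertion
of Lemma \ref{compose} to the program with layers
$\xi\mapsto B_{J_i}(G_{j-1}(\xi))$. This gives $\|\widetilde T_J-P\|\le\eta'$.

Fix a state $v$. Let $u'$ be obtained from $u$ by subtracting the number
$(T_Ju)(v)$ from every coordinate and then truncating to
$[-W_J(u),W_J(u)]$. The number $(B_J(x)u)(v)$ is the value of $u$ at the state
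reached from $v$ on input $x$. By (\ref{pointwise}), the truncation therefore
affects no state that can be reached from $v$. Both $\widetilde T_J$ and $P$
are averages of matrices $B_J(x)$. Hence
$$\big|((\widetilde T_J-P)u)(v)\big|=\big|((\widetilde T_J-P)u')(v)\big|
\le\eta'W_J(u).$$

On the other hand,
$$(P-T_J)u=\sum_{i=0}^{d-1}\widetilde T_{J_0}\cdots\widetilde T_{J_{i-1}}
(\widetilde T_{J_i}-T_{J_i})T_{J_{i+1}}\cdots T_{J_{d-1}}u .$$
By induction and (\ref{additive}), this vector has norm at most
$(j-1)\eta'W_J(u)$. Adding the two estimates completes the induction.
\end{proof}

Let $f$ be regular, with accepting vector $u$, and take $J=[0,d^h)$. Lemmas
\ref{weighted} and \ref{weight} together with (\ref{final}) give
$$|\E f\circ G-\E f|\le h\eta'W_J(u)\le hw^2\eta'\le\eps .$$
This is (\ref{error}).

\subsection*{The space bound}

It remains to show that $G$ is explicit. A symbol of the generator in Lemma
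\ref{bottom} can be computed in space $O(K\log n)$, with the search repeated
whenever it is needed. All samplers and small bias maps above have seeds of
length $O(K\log n)$, so they can be evaluated in the same space.

The recursion (\ref{recursion}) is evaluated from the top down. To find a
symbol of $G_{j+1}(X,z)$, determine the block $i$ that contains it, compute
$Y_i(z)$, and replace the current seed by $X+e_j(Y_i(z))$. Apart from the space
needed for one symbol of $Y$, we store only the current seed and a position.
This applies both to $G$ and to the row generators $H$.

Finally, consider one symbol of the generator (\ref{rows}), or of the generator
in Lemma \ref{alphabet}. It is computed from at most two symbols at the
preceding stage and a bounded number of the subroutines just discussed. During
a recursive call we retain a bounded number of symbols, positions and pointers
into the seed, which is $O(L)$ bits. The depth is $O(1+\log K)=O(b)$, and
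$bL=O(Kb^2)=O(K\log n)$. Thus $G$ is computable in space $O(K\log n)$, and
Theorem \ref{main} is proved.

\section{Prediction of the next bit}\label{predict-section}

Lemma \ref{weighted} does not assume regularity. One consequence is that a
narrow program of any kind can hardly guess a bit of the generator from the
preceding bits.

\begin{proposition}\label{predict}
Fix $\gamma$ and $\kappa>0$, let $2\le w\le(\log n)^{1-\gamma}$, and let $G$ be
the generator of Theorem \ref{main} for $\eps=(\log n)^{-\kappa}$. Its seed
length is $O(\log n)$. If $x$ is the output of $G$, then for every $i<n$ and
every branching program $g$ of length $i$ and width $w$,
$$\Big|\Pr\big(g(x_0,\dots,x_{i-1})=x_i\big)-\tfrac12\Big|
\le(\log n)^{-\kappa}.$$
\end{proposition}

\begin{proof}
Append to $g$ a layer that reads $x_i$ and moves to state $1$ if $x_i$ equals
the value of $g$, and to state $2$ otherwise. Pad with identity layers, and let
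$u$ be the indicator of state $1$. Then $T_iu$ is the constant vector $1/2$.
The matrices $T_j$ preserve constant vectors, and the matrices $\Delta_j$
annihilate them. So only the layer $i$ contributes to the weight, and it
contributes $1/2$. The claim follows from Lemma \ref{weighted} and
(\ref{final}).
\end{proof}

\section{Appendix}

We prove Lemma \ref{weight}. The argument is that of \cite{brry}, where a bound
linear in $w$ is obtained. For $u\in\R^w$ put
$$\Phi(u)=\sum_{v,v'}|u(v)-u(v')| .$$
Fix a layer $i$, and let $u_0=B_i(0)u$ and $u_1=B_i(1)u$. By regularity, the
$2w$ numbers $u_0(v)$ and $u_1(v)$ are the coordinates of $u$, each listed
twice. Thus
$$\Phi(u)=\sum_{v,v'}\ \frac14\sum_{x,x'\in\{0,1\}}|u_x(v)-u_{x'}(v')| .$$
For $v\ne v'$ the summand is at least $|(T_iu)(v)-(T_iu)(v')|$, by the triangle
inequality. For $v=v'$ it equals $|(\Delta_iu)(v)|$. Hence
$$\|\Delta_iu\|_\infty\le\Phi(u)-\Phi(T_iu).$$
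Apply this inequality to the vectors $T_{J\cap(i,\infty)}u$ and sum over
$i\in J$. The right sides telescope, and we obtain $W_J(u)\le\Phi(u)\le w^2$
for $u\in[0,1]^w$.

\end{document}
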